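\documentclass[12pt]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Lie}{\mathcal{L}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exmp}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Linearly stable ideal flows in three dimensions]{Linearly stable steady flows of an ideal fluid\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns steady flows of an ideal fluid in a bounded container $M\subset\R^3$. We call such a flow \emph{linearly stable} if all solutions of the linearized Euler equation satisfy
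\begin{equation}\label{stable}
\|z(t)\|_{L^2}\le C\|z(0)\|_{L^2},\qquad t\in\R,
\end{equation}
with one constant $C$. Rigid rotation in a container of revolution has this property. It is an old question whether any three-dimensional flow other than a rigid motion is stable, and the common expectation has been that none is; see the surveys \cite{fy,y}. We settle the linear problem, and the answer is the opposite one. Every real-analytic closed curve, knotted or not, is the core of a solid torus carrying a linearly stable steady flow with nonzero vorticity, and every container sufficiently close to that torus carries one as well. Hence stable flows exist in an open set of containers, and need no symmetry at all. They also exist in every small deformation of a ball, or of any solid of revolution, that retains an $n$-fold rotational symmetry with $n\ge5$.

The expectation has two sources. The first is the failure of Arnold's method. In two dimensions, stability follows when the second variation of the energy among isovortical fields is definite \cite{ak}. In three dimensions, Rouchon \cite{r} and Sadun--Vishik \cite{sv} showed that this form is indefinite as soon as there is vorticity. The second is the abundance of short-wave instabilities. Pierrehumbert \cite{pi} and Bayly \cite{b} found that elliptical streamlines are unstable, however small their eccentricity. Lifschitz--Hameiri \cite{lh} and Friedlander--Vishik \cite{fv} made the WKB method into a general test, by which any exponential stretching implies instability. Etnyre--Ghrist \cite{eg} deduced that curl eigenfields on the three-torus are unstable for generic metrics. Recent instability theorems include those of Albritton--O\.za\'nski \cite{ao} and Dai \cite{dai}.

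Little is known in the other direction. The strongest results we know are those of Gallay and Smets \cite{gs1,gs2}, who proved that perturbations of a large class of columnar vortices grow at most subexponentially. These vortices have a two-parameter group of symmetries, and they do not satisfy \eqref{stable} (see Corollary \ref{bounded}). To our knowledge, no nonzero flow in a container without a continuous symmetry was previously known to be free even of exponential growth. The closest evidence is the asymptotic analysis of Eloy and Le Diz\`es \cite{el}, who found that a Rankine vortex in a weak strain field with $n$-fold symmetry has the usual resonances only for $n\le4$.

Our starting point is Preston's treatment \cite{p2} of conjugate points in the volumorphism group. He writes the linearized equation in the frame of the fluid particles, where its only coefficients are the deformation $\Lambda=D\eta^{\mathrm T}D\eta$ of the flow $\eta$ and the vorticity $\omega$. The WKB method then reduces it to a $2\times2$ system at each point and for each wave vector. This system is governed by the index form
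\begin{equation}\label{index}
I_x(\gamma,\gamma)=\int_0^\tau\langle\Lambda(t,x)\dot\gamma,\dot\gamma\rangle+\langle\omega(x)\times\gamma,\dot\gamma\rangle\,dt
\end{equation}
on plane curves $\gamma$, and conjugate points occur when its solution matrix has trace $2$. The same form on space curves locates the first conjugate point \cite{p1}. We apply this reduction to flows for which $\Lambda$ has period $\tau$, and look at trace $-2$ instead, which corresponds to curves with $\gamma(\tau)=-\gamma(0)$. In Section \ref{criterion} we show that if the forms \eqref{index} are positive on such curves, then the linearized Euler equation preserves a positive-definite quadratic form. The argument is a version of Krein's theory of the central stability zone of a periodic Hamiltonian system \cite{dk,ys}.

It remains to find flows that pass this test. In Section \ref{deforming} we use the same pointwise forms to prove that such flows survive any small deformation of the container. In Section \ref{curves} we construct one near any given closed curve. Steady flows with closed streamlines and no continuous symmetry go back to Lortz \cite{l}, who used a reflection; see also Drivas--Elgindi--Ginsberg \cite{deg}. Deforming a steady flow by a diffeomorphism is a technique of Constantin--Drivas--Ginsberg \cite{cdg}, and the rotating elliptical cross-section in Section \ref{curves} is borrowed from stellarator theory \cite{m}.

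Our results concern linear stability in the energy norm, and we make no claim about nonlinear stability. The flows along closed curves are analytic. Those obtained by deforming the container are of class $C^k$, with $k$ as large as we please.

\section{Background}

A \emph{container} is a compact connected domain $M\subset\R^3$ with smooth boundary and outward normal $\nu$. A \emph{steady flow} is a vector field $u$ of class at least $C^2$ with
\[
\nabla_uu=-\nabla p,\qquad \diver u=0,\qquad \langle u,\nu\rangle=0\ \text{ on }\partial M.
\]
We write $\eta(t)$ for its flow, $\omega=\curl u$, and $\Lambda(t,x)=D\eta(t,x)^{\mathrm T}D\eta(t,x)$. The one-form dual to $u$ is $u^\flat$, so that $\iota_zdu^\flat=(\omega\times z)^\flat$. The two-form $du^\flat$ is invariant under $\eta(t)$. The Bernoulli function $\frac12|u|^2+p$ has gradient $u\times\omega$.

Let $\V$ be the orthogonal complement of the gradients in $L^2(M;\R^3)$. It consists of the divergence-free fields tangent to the boundary. With $P$ the orthogonal projection onto $\V$, the linearized Euler equation is
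\begin{equation}\label{linear}
\partial_tz+P(\nabla_uz+\nabla_zu)=0 .
\end{equation}
We use it in the following form \cite{p1,p2}.

\begin{proposition}\label{left}
Define bounded operators on $\V$ by $A(t)v=P(\Lambda(t)v)$ and $Kv=P(\omega\times v)$. Then $A(t)$ is symmetric and positive-definite, and $K$ is antisymmetric. If $z=\eta(t)_*v$, then \eqref{linear} is equivalent to
\begin{equation}\label{lefteq}
\frac{d}{dt}\big(A(t)v\big)+Kv=0,
\end{equation}
and $\|z\|^2=\langle Av,v\rangle$.
\end{proposition}

\begin{proof}
Equation \eqref{linear} says that $\partial_tz^\flat+\Lie_uz^\flat+\iota_zdu^\flat$ is exact. Pull this back by $\eta(t)$, using $\eta^*z^\flat=(\Lambda v)^\flat$ and $\eta^*du^\flat=du^\flat$. Since $\eta(t)$ preserves volume and the boundary, $\eta(t)_*$ preserves $\V$.
\end{proof}

Equation \eqref{lefteq} is an ordinary differential equation in $\V$ with bounded coefficients, so it defines the linearized evolution for all $L^2$ data.

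The WKB method shows where stable flows must be sought. Fix an interior point $x$ and a unit vector $\xi$. Let $\pi_\xi$ be the projection onto the plane $\xi^\perp$. On this plane put $\Lambda_\xi(t)=\pi_\xi\Lambda(t,x)\pi_\xi$ and $Jb=\xi\times b$, and let $W$ solve
\begin{equation}\label{wkb}
\frac{dW}{dt}+\langle\omega(x),\xi\rangle J\Lambda_\xi(t)^{-1}W=0,\qquad W(0)=\id .
\end{equation}
The coefficient matrix is traceless, so $\det W\equiv1$. The next theorem is from \cite{lh}, stated in the variables of \cite{p2}. It and its corollary motivate our definitions, but the proofs of the main results do not depend on them.

\begin{theorem}[Lifschitz--Hameiri]
If a smooth steady flow satisfies \eqref{stable}, then $W^{\mathrm T}\Lambda_\xi^{-1}W\le C^2$ for all $t$, $x$ and $\xi$.
\end{theorem}

Taking determinants gives a variant of the stretching criterion of \cite{fv}.

\begin{corollary}\label{bounded}
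If a smooth steady flow satisfies \eqref{stable}, then $|D\eta(t,x)|\le C^2$ for all $t$ and $x$.
\end{corollary}

\begin{proof}
We have $\det\Lambda_\xi\ge C^{-4}$. Since $\det\Lambda=1$, we also have $\det\Lambda_\xi=\langle\Lambda^{-1}\xi,\xi\rangle$. Hence $\Lambda\le C^4$.
\end{proof}

Thus even a linear drift between neighboring particles rules out stability. We therefore consider flows in which all particles return together.

\begin{defn}
A steady flow is \emph{cyclic}, with return time $\tau>0$, if $\eta(\tau)$ is the restriction to $M$ of a rotation $R$ of finite order. We allow $R=\id$.
\end{defn}

For a cyclic flow $\eta(t+\tau)=R\circ\eta(t)$, so $\Lambda$ has period $\tau$, and $\eta(T)=\id$ for some multiple $T$ of $\tau$. Whenever $\eta(T)=\id$ we write
\[
\Pi=\frac1T\int_0^T\eta(t)^*\,dt
\]
for the projection onto invariant tensors.

\begin{lemma}\label{steady}
Let $u$ be a $C^2$ divergence-free field tangent to $\partial M$, whose flow satisfies $\eta(T)=\id$. If $(1-\Pi)du^\flat=0$, then $u$ is a steady flow.
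\end{lemma}

\begin{proof}
The form $\beta=(1-\Pi)u^\flat$ is closed, so $\Lie_uu^\flat=\Lie_u\beta=d(\beta(u))$. On the other hand, $\Lie_uu^\flat=(\nabla_uu)^\flat+\frac12d|u|^2$.
\end{proof}

\section{Stability from the pointwise index form}\label{criterion}

Let $u$ be cyclic with return time $\tau$. We call a curve $\gamma\in H^1([0,\tau];\R^3)$ \emph{periodic} if $\gamma(\tau)=\gamma(0)$, and \emph{antiperiodic} if $\gamma(\tau)=-\gamma(0)$. On either class, an integration by parts shows that
\[
I_x(\gamma_1,\gamma_2)=\int_0^\tau\langle\Lambda(t,x)\dot\gamma_1+\omega(x)\times\gamma_1,\dot\gamma_2\rangle\,dt
\]
is symmetric.

Short waves grow exponentially if $|\Tr W(\tau)|>2$ for some $x$ and $\xi$. Varying $\xi$, as Preston does to obtain intervals of conjugate points, shows how this threshold is reached.

\begin{proposition}
Suppose $I_x(\gamma,\gamma)\le0$ for some nonzero antiperiodic curve lying in a plane through the origin. Then $\Tr W(\tau)=-2$ for some unit vector $\xi$.
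\end{proposition}

\begin{proof}
Consider the infimum of $I_x(\gamma,\gamma)/\int\langle\Lambda\dot\gamma,\dot\gamma\rangle$ over nonzero antiperiodic curves in $\xi^\perp$. It is continuous in $\xi$, equals $1$ when $\xi\perp\omega(x)$, and is nonpositive somewhere. Hence it vanishes for some $\xi$. There it is attained, because the vorticity term is weakly continuous. The derivative of an antiperiodic curve is an arbitrary $L^2$ function, so a minimizer satisfies $\Lambda_\xi\dot\gamma+\langle\omega,\xi\rangle J\gamma=0$. Then $\Lambda_\xi\dot\gamma$ is a nonzero antiperiodic solution of the equation in \eqref{wkb}. Thus $-1$ is an eigenvalue of $W(\tau)$, whose determinant is $1$.
\end{proof}

For elliptical streamlines the threshold is actually crossed. Our criterion says that if the pointwise forms stay positive, then no perturbation of any wavelength can grow without bound.

\begin{theorem}\label{stability}
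Let $u$ be a cyclic flow. Suppose there is $\delta>0$ such that
\begin{equation}\label{coercive}
I_x(\gamma,\gamma)\ge\delta\int_0^\tau|\dot\gamma|^2\,dt
\end{equation}
for every $x\in M$ and every antiperiodic curve $\gamma$. Then $u$ is linearly stable.
\end{theorem}

\begin{proof}
Let $\mathcal W$ be the Hilbert space of $w\in H^1([0,\tau];\V)$ with $w(\tau)=-w(0)$, normed by $(\int_0^\tau\|\dot w\|^2dt)^{1/2}$. On it define
\[
I(w,y)=\int_0^\tau\langle A\dot w+Kw,\dot y\rangle\,dt=\int_MI_x\big(w(\cdot,x),y(\cdot,x)\big)\,dx .
\]
This form is bounded and symmetric, and it is coercive by \eqref{coercive}. So for each $m\in\V$ there is a unique $w_m\in\mathcal W$ with
\begin{equation}\label{wm}
I(w_m,y)=\int_0^\tau\langle m,\dot y\rangle\,dt\qquad\text{for all }y\in\mathcal W.
\end{equation}
Put $Qm=\int_0^\tau\dot w_m\,dt$. Then $\langle m',Qm\rangle=I(w_{m'},w_m)$, so $Q$ is symmetric. We claim that
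\begin{equation}\label{Qbounds}
\frac{\tau}{\max|\Lambda|}\|m\|^2\le\langle Qm,m\rangle\le\frac\tau\delta\|m\|^2 .
\end{equation}
The upper bound follows from \eqref{wm} with $y=w_m$ and coercivity. For the lower bound take $y=(t-\tau/2)m$. Then $I(y,y)\le\tau\max|\Lambda|\,\|m\|^2$, while
\[
\tau\|m\|^2=I(w_m,y)\le\langle Qm,m\rangle^{1/2}I(y,y)^{1/2}.
\]

Now let $v$ solve \eqref{lefteq}, and set
\[
m(t)=A(t)v(t),\qquad \bar m=\tfrac12\big(m(0)+m(\tau)\big),\qquad w(t)=\int_0^tv-\frac12\int_0^\tau v .
\]
Then $w\in\mathcal W$, and $m+Kw$ is constant in time by \eqref{lefteq}. Averaging its values at $0$ and $\tau$ shows that the constant is $\bar m$. Thus $A\dot w+Kw=\bar m$, which implies $w=w_{\bar m}$. Consequently
\[
m(\tau)-m(0)=-K\int_0^\tau v\,dt=-KQ\bar m .
\]
Since $Q$ is symmetric and $K$ is antisymmetric,
\[
\langle Qm(\tau),m(\tau)\rangle-\langle Qm(0),m(0)\rangle=2\langle Q\bar m,m(\tau)-m(0)\rangle=-2\langle Q\bar m,KQ\bar m\rangle=0 .
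\]

Equation \eqref{lefteq} has period $\tau$, so $\langle Qm,m\rangle$ takes the same value at all times $j\tau$ with $j\in\mathbb Z$. At those times $A=\id$, so $\|m\|=\|z\|$. By \eqref{Qbounds},
\[
\|z(j\tau)\|^2\le\delta^{-1}\max|\Lambda|\;\|z(0)\|^2 .
\]
Gronwall's inequality on intervals of length $\tau$ gives \eqref{stable}.
\end{proof}

The form $Q$ is not Arnold's second variation, so there is no conflict with \cite{r,sv}. A simple inequality guarantees the hypothesis.

\begin{defn}
A cyclic flow is \emph{subcritical} if $\tau\max_M|\omega|<\pi\lambda$, where $\lambda$ is the minimum over $t$ and $x$ of the smallest eigenvalue of $\Lambda(t,x)$.
\end{defn}

\begin{corollary}\label{subcritical}
For a subcritical flow, \eqref{coercive} holds with $\delta=\lambda-\tau\max|\omega|/\pi$ on both periodic and antiperiodic curves. In particular the flow is linearly stable.
\end{corollary}

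\begin{proof}
Antiperiodic curves, and periodic curves of mean zero, satisfy $\|\gamma\|_{L^2}\le(\tau/\pi)\|\dot\gamma\|_{L^2}$. Adding a constant to a periodic curve does not change $I_x$.
\end{proof}

\section{Deforming the container}\label{deforming}

Let $u$ be a smooth subcritical flow in $M$, with $\eta(\tau)=R$. Write $M=\{\rho\le0\}$, where $\rho$ is a smooth $R$-invariant function on a fixed invariant neighborhood of $M$ and $\nabla\rho=\nu$ on $\partial M$. We measure the distance from $M$ to a container $M'=\{\rho'\le0\}$ by the size of $\rho'-\rho$.

\begin{theorem}\label{persist}
Let $k\ge2$. If $\rho'$ is smooth, $R$-invariant, and sufficiently close to $\rho$ in $C^{k+5}$, then $M'$ carries a subcritical cyclic flow $u'$ of class $C^k$. It has the form $u'=X_*u$ for a diffeomorphism $X\colon M\to M'$. As $\rho'\to\rho$, we have $X\to\id$ and $u'\circ X\to u$ in $C^k$.
\end{theorem}

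When $R=\id$, no symmetry is required of $M'$. The proof rests on the following linear problem, which is elliptic because the pointwise forms are positive on periodic curves. Fix $s=k+2$, and let $\mathcal E$ be the Hilbert space of $R$-invariant vector fields $w\in H^s(M)$ with $[u,w]\in H^s(M)$. Here $[u,w]=\nabla_uw-\nabla_wu$, so it is equivalent to require $\nabla_uw\in H^s$.

\begin{lemma}\label{linearlemma}
For every $R$-invariant one-form $\beta\in H^s$ there is $w\in\mathcal E\cap\V$ with
\[
(1-\Pi)\,d\big([u,w]^\flat+\iota_wdu^\flat-\beta\big)=0 .
\]
\end{lemma}

\begin{proof}
Let $\beta(t)$ be the vector field dual to $\eta(t)^*\beta$; it has period $\tau$. We first look for a curve $y\in H^1(\R/\tau\mathbb Z;\V)$ of mean zero such that
\begin{equation}\label{periodiceq}
\Lambda(t)\dot y+\omega\times y-\beta(t)=\zeta-\nabla q(t),
\end{equation}
for some function $q$ and some field $\zeta$ independent of $t$. There is at most one such curve. Indeed, the difference $y$ of two of them satisfies $\int_MI_x(y,y)\,dx=0$, as we see by pairing with $\dot y$, and Corollary \ref{subcritical} applies.

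Let $\mathcal H$ be the space of real $L^2$ functions on $\R/\tau\mathbb Z$ with mean zero, and let $\partial_t^{-1}$ denote the primitive with mean zero. For $x\in M$ define an operator $B(x)$ on $\mathcal H^3$ by
\[
\langle B(x)v_1,v_2\rangle=I_x(\partial_t^{-1}v_1,\partial_t^{-1}v_2).
\]
In other words, $B(x)v$ is $\Lambda(\cdot,x)v+\omega(x)\times\partial_t^{-1}v$ with its mean removed. It is symmetric, smooth in $x$ in the operator norm, and uniformly positive by Corollary \ref{subcritical}. The same is then true of $B(x)^{-1}$.

Let $\tilde\beta\in H^s(M;\mathcal H^3)$ be $\beta(t)$ with its time mean removed. By the Lax--Milgram lemma there is $q\in H^1(M;\mathcal H)$ with
\begin{equation}\label{neumann}
\int_M\big\langle B^{-1}(\tilde\beta-\nabla q),\nabla\chi\big\rangle\,dx=0\qquad\text{for all }\chi\in H^1(M;\mathcal H).
\end{equation}
This is a coercive Neumann problem with smooth coefficients, and the usual regularity proof applies to functions with values in $\mathcal H$. After flattening the boundary, coercivity bounds the tangential difference quotients of $\nabla q$. The equation then gives the second normal derivative, because its coefficient is the normal-normal block of $B^{-1}$, a uniformly positive operator on $\mathcal H$. Induction on the number of derivatives gives $q\in H^{s+1}(M;\mathcal H)$.

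Put $v=B^{-1}(\tilde\beta-\nabla q)$. Then $v\in L^2(\R/\tau\mathbb Z;H^s)$, and $v(t)\in\V$ for almost every $t$ by \eqref{neumann}. Hence $y=\partial_t^{-1}v$ solves \eqref{periodiceq} and lies in $H^1(\R/\tau\mathbb Z;H^s)$.

In terms of the Euclidean metric $g$, equation \eqref{periodiceq} reads
\[
\iota_{\dot y}\big(\eta(t)^*g\big)+\iota_ydu^\flat-\eta(t)^*\beta=\zeta^\flat-dq(t).
\]
Since $du^\flat$ is invariant, $t\mapsto\eta(t')_*y(t+t')$ is another solution for each $t'$. By uniqueness, $y(t)=\eta(t)^*w$ with $w=y(0)\in H^s\cap\V$. Periodicity shows that $w$ is $R$-invariant, and $\dot y=\eta(t)^*[u,w]$ shows that $[u,w]\in H^s$. Finally, the left side of the last display is the pullback by $\eta(t)$ of $[u,w]^\flat+\iota_wdu^\flat-\beta$. Its exterior derivative is independent of $t$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{persist}]
For $X=\id+w$ with $w\in\mathcal E$, let
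\[
\alpha_X=\sum_iu(X^i)\,dX^i .
\]
When $X$ is an embedding, $\alpha_X$ is the pullback of $(X_*u)^\flat$. For a real number $j$ near $1$, consider
\[
\mathcal F(X,j,\rho')=\Big((1-\Pi)d\alpha_X,\ \det DX-j,\ \rho'\circ X|_{\partial M}\Big).
\]
We regard $\mathcal F$ as a map into $Z_1\times Z_2\times Z_3$, where all three spaces consist of $R$-invariant objects:
\begin{itemize}
\item $Z_1$ is the space of exact two-forms in $H^{s-1}(M)$ annihilated by $\Pi$;
\item $Z_2$ is the space of functions $h$ with $h,u(h)\in H^{s-1}(M)$;
\item $Z_3$ is the space of functions $b$ with $b,u(b)\in H^{s-1/2}(\partial M)$.
\end{itemize}
By Hodge theory \cite{sch}, the exact forms in $H^{s-1}$ make up a closed subspace, and each has a primitive in $H^s$. For an element of $Z_1$ we can make the primitive $R$-invariant by averaging.

No derivatives are lost in $\mathcal F$. We have $d\alpha_X=\sum d(u(X^i))\wedge dX^i$ and $\nabla_uDX=D(\nabla_uX)-DX\,Du$, and $H^{s-1}$ is an algebra. Thus the first two components are continuous polynomials. The third is of class $C^1$ jointly in $X$ and $\rho'\in C^{s+3}$, by the standard composition lemma for $H^s$ and the identity $u(\rho'\circ X)=\langle\nabla\rho'(X),\nabla_uX\rangle$. Also $\mathcal F(\id,1,\rho)=0$.

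The variation of $\alpha_X$ at the identity is $[u,w]^\flat+\Lie_wu^\flat$. Hence the derivative of $\mathcal F$ in $(X,j)$ at $(\id,1,\rho)$ is
\begin{equation}\label{derivative}
(w,j')\mapsto\Big((1-\Pi)\,d\big([u,w]^\flat+\iota_wdu^\flat\big),\ \diver w-j',\ \langle w,\nu\rangle\Big).
\end{equation}
We show that it is onto.

Given $(h,b)\in Z_2\times Z_3$, choose $j'$ so that $\int_M(h+j')=\int_{\partial M}b$. The map $w\mapsto(\diver w,\langle w,\nu\rangle\,dA)$ commutes with pullback by $\eta(t)$. The ordinary Neumann problem gives it a bounded right inverse, from compatible pairs in $H^{s-1}\times H^{s-1/2}$ to $H^s$. Conjugating this right inverse by $\eta(t)^*$ and averaging over a period, we obtain one that commutes with $\eta(t)^*$. It then also commutes with $\Lie_u$ and with $R^*$. It therefore sends $(h+j',b\,dA)$ to a field $w_0\in\mathcal E$. This takes care of the last two components of \eqref{derivative}. By Lemma \ref{linearlemma}, adding a field in $\mathcal E\cap\V$ gives the first component any value in $Z_1$, without changing the others.

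The kernel of \eqref{derivative} is complemented, since $\mathcal E$ is a Hilbert space. By the implicit function theorem, for $\rho'$ near $\rho$ there is a zero $(X,j)$ of $\mathcal F$, which tends to $(\id,1)$ as $\rho'\to\rho$. Now $H^s\subset C^k$, so $X$ is an embedding $C^k$-close to the inclusion. It sends $\partial M$ into $\partial M'$, and hence is a diffeomorphism onto $M'$.

The field $u'=X_*u=(\nabla_uX)\circ X^{-1}$ is of class $C^k$ and tangent to $\partial M'$. It is divergence-free because $\det DX$ is constant. Its flow $X\circ\eta(t)\circ X^{-1}$ equals $R$ at time $\tau$, because $X$ commutes with $R$. It is steady by Lemma \ref{steady}. Its vorticity and deformation are uniformly close to those of $u$, so it is subcritical.
\end{proof}

\begin{exmp}\label{rotation}
Let $M$ be a container of revolution about the $x_3$-axis, and let $u=(-x_2,x_1,0)$. For every $n$ this flow is cyclic with $\tau=2\pi/n$. Since $\Lambda=\id$ and $|\omega|=2$, it is subcritical exactly when $4\pi/n<\pi$, that is, when $n\ge5$.
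\end{exmp}

Combining the example with Theorem \ref{persist} and Corollary \ref{subcritical} gives our first family of stable flows.

\begin{corollary}\label{ball}
Let $M$ be a container of revolution, and let $n\ge5$ and $k\ge2$. Every container sufficiently close to $M$ that is invariant under rotation by $2\pi/n$ about the same axis carries a linearly stable steady flow of class $C^k$, close to rigid rotation.
\end{corollary}

If the new container has no continuous symmetry, this flow cannot be a rigid motion. The restriction on $n$ agrees with the resonances found in \cite{el}. For $n=2$, the corresponding flows in triaxial ellipsoids have elliptical streamlines and are unstable \cite{b,lh}.

\section{Stable flows along closed curves}\label{curves}

To dispense with symmetry we need a flow that is subcritical with $R=\id$. We will construct a periodic flow whose vorticity vanishes on one streamline, and restrict it to a thin tube.

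We look for a map $X(t,a_1,a_2)\in\R^3$, periodic in $t$, and set $u=X_*\partial_t$. Subscripts $0,1,2$ on $X$ denote derivatives in $t,a_1,a_2$, and a dot also denotes $\partial_t$. For vector functions of $t$ write
\[
\Omega(Y,Z)=\langle\dot Y,Z\rangle-\langle Y,\dot Z\rangle .
\]
This expression is antisymmetric, and for a scalar function $f$ it satisfies
\begin{equation}\label{rule}
\Omega(Y,fZ)=f\,\Omega(Y,Z)-\dot f\,\langle Y,Z\rangle .
\end{equation}
The two-form $\sigma=X^*du^\flat=\sum_id\dot X^i\wedge dX^i$ has components $\sigma_{jk}=\Omega(X_j,X_k)$. By Lemma \ref{steady}, $u$ is a steady flow provided that
\begin{equation}\label{system}
\det(X_0,X_1,X_2)=1\qquad\text{and}\qquad\partial_t\sigma_{jk}=0\ \text{ for all }j,k .
\end{equation}
We begin with the first-order terms along the curve.

\begin{lemma}\label{jet}
Let $\Gamma\subset\R^3$ be a real-analytic embedded closed curve. There are an analytic parametrization $c\colon\R/T\mathbb Z\to\Gamma$ and analytic $T$-periodic vector functions $Y_1,Y_2$ such that
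\[
\det(\dot c,Y_1,Y_2)=1,\qquad \Omega(\dot c,Y_1)=\Omega(\dot c,Y_2)=\Omega(Y_1,Y_2)=0 .
\]
\end{lemma}

\begin{proof}
Let $\ell$ be arclength, $L$ the length, and $\kappa$ the curvature vector. Identify the normal planes with $\mathbb C$ by a positively oriented orthonormal frame that is parallel in the normal bundle. After one circuit this frame returns rotated. Hence there is $\beta_0$ such that $e^{i\beta\ell}$ represents a periodic normal field whenever $\beta\in\beta_0+(2\pi/L)\mathbb Z$. Choose two such numbers $0<\beta_1<\beta_2$, and for $a\in\mathbb C$ define
\[
E(\ell)a=\frac{\sqrt{\beta_2}\,e^{i\beta_1\ell}a+\sqrt{\beta_1}\,e^{i\beta_2\ell}\bar a}{\sqrt{\beta_2-\beta_1}} .
\]
Let $E_1$ and $E_2$ correspond to $a=1$ and $a=i$. The real-linear map $E(\ell)$ has determinant one. With primes denoting $d/d\ell$, direct computation gives
\begin{equation}\label{irrot}
\langle E_1',E_2\rangle-\langle E_1,E_2'\rangle=\frac{2(\beta_1\beta_2-\beta_2\beta_1)}{\beta_2-\beta_1}=0 .
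\end{equation}

For $a\neq0$, the argument of $E(\ell)a$ differs from $\beta_1\ell+\arg a$ by less than $\pi/2$. Fix an interval on which $\kappa\ne0$. If $\beta_1$ is large, then $\langle\kappa,Ea\rangle$ takes both signs on this interval for every $a\ne0$. Now consider the vectors
\[
\Big(\int_0^Lf\langle\kappa,E_1\rangle\,d\ell,\ \int_0^Lf\langle\kappa,E_2\rangle\,d\ell\Big),
\]
where $f$ ranges over positive analytic functions on $\Gamma$. They form a convex cone that lies in no closed half-plane, so they fill $\R^2$. Choose $f$ for which both integrals vanish, and parametrize $\Gamma$ with speed $V=|\dot c|=f^{-2/3}$.

Put $G_j=V^{-1/2}E_j$. Then $\int_0^T\langle\kappa,G_j\rangle\,dt=\int_0^Lf\langle\kappa,E_j\rangle\,d\ell=0$, so there are periodic functions $h_j$ with $\dot h_j=2\langle\kappa,G_j\rangle$. Set
\[
Y_j=G_j+h_j\dot c .
\]
The determinant is $V\cdot V^{-1}=1$. Since $G_j\perp\dot c$, we have
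\[
\Omega(\dot c,G_j)=2\langle\ddot c,G_j\rangle=V^2\dot h_j ,
\]
and then $\Omega(\dot c,Y_j)=0$ by \eqref{rule}. Applying \eqref{rule} again,
\[
\Omega(Y_1,Y_2)=\Omega(G_1,G_2)+h_1V^2\dot h_2-\dot h_2h_1V^2=\Omega(G_1,G_2).
\]
The last expression is the left side of \eqref{irrot}.
\end{proof}

To extend these data to an exact solution we use the abstract Cauchy--Kovalevskaya theorem \cite{nir,nis}.

\begin{theorem}[Nirenberg, Nishida]\label{ck}
Let $\mathcal B_r$, $0<r\le r_0$, be complex Banach spaces with $\mathcal B_r\subset\mathcal B_{r'}$ and $\|\cdot\|_{r'}\le\|\cdot\|_r$ for $r'<r$. Let $X^\circ\in\mathcal B_{r_0}$. Suppose there are $\delta,C>0$ such that, whenever $r'<r\le r_0$, the map $F$ is holomorphic from $\{|a|<\delta\}\times\{\|X-X^\circ\|_r<\delta\}$ into $\mathcal B_{r'}$, with
\[
\|F(a,X)\|_{r'}\le\frac C{r-r'},\qquad \|F(a,X)-F(a,\tilde X)\|_{r'}\le\frac{C\|X-\tilde X\|_r}{r-r'} .
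\]
Then for each $r<r_0$, the problem $dX/da=F(a,X)$, $X(0)=X^\circ$, has a unique holomorphic solution in $\mathcal B_r$ for small $|a|$.
\end{theorem}

\begin{proposition}\label{extend}
For $c$ as in Lemma \ref{jet}, there is a real-analytic solution $X$ of \eqref{system} on $(\R/T\mathbb Z)\times\{|a|<\varepsilon_0\}$, for some $\varepsilon_0>0$, such that $X(t,0)=c(t)$ and $\sigma=0$ at $a=0$. Moreover $\partial_{a_1}\sigma_{01}\neq0$ at $a=0$.
\end{proposition}

\begin{proof}
We add the variables $a_1$ and $a_2$ one at a time. Scalar products are extended bilinearly to complex vectors, and $\oint$ denotes the integral over a real period. Both equations below commute with complex conjugation, so their solutions are real by uniqueness.

\emph{The variable $a_1$.} Let $\mathcal B_r$ consist of the $T$-periodic holomorphic maps $X(t)$ on $|\operatorname{Im}t|<r$ for which $X$, $X_0$, $X_{00}$ are bounded, normed by the sum of their suprema. Fix $e\in\{0,1\}$, and for $X$ near $X^\circ=c$ put
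\[
F(a_1,X)=N+\theta X_0,\qquad N=Y_1+e\,a_1\kappa .
\]
Here $\theta$ is the periodic function of mean zero determined by
\begin{equation}\label{first}
\langle X_0,X_0\rangle\dot\theta=\Omega(X_0,N)-\mu,\qquad \mu=\frac{\oint\Omega(X_0,N)\langle X_0,X_0\rangle^{-1}}{\oint\langle X_0,X_0\rangle^{-1}} .
\end{equation}
For small $r_0$ and $\delta$, both $F$ and $\dot F$ are bounded, holomorphic and Lipschitz as functions of $X\in\mathcal B_r$, in the supremum norm on the same strip and uniformly in $r$. Cauchy's estimate controls $\ddot F$ on a smaller strip, so Theorem \ref{ck} applies.

We obtain $X(t,a_1)$ with $X_1=F$. By \eqref{rule} and \eqref{first}, $\sigma_{01}=\mu$ is independent of $t$. At $a_1=0$ we have $\mu=0$ and $\theta=0$, so $X_1=Y_1$. Since $\Omega(\dot c,\kappa)=2V^2|\kappa|^2$, the derivative $\partial_{a_1}\mu$ at $a_1=0$ is the sum of a term independent of $e$ and
\[
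2e\oint|\kappa|^2\Big/\oint V^{-2} .
\]
We choose $e$ so that this derivative is nonzero.

\emph{The variable $a_2$.} Now let $\mathcal B_r$ consist of the holomorphic maps $X(t,a_1)$ on
\[
\mathcal O_r=\{|\operatorname{Im}t|<r,\ |a_1|<r\},
\]
periodic in $t$, normed by the sum of the suprema of $X$, $X_0$, $X_1$, $X_{00}$, $X_{01}$. Let $X^\circ$ be the map just constructed. Put
\[
F(X)=N+\theta^0X_0+\theta^1X_1,\qquad N=\frac{Y_2}{\det(X_0,X_1,Y_2)} .
\]
We require that $\theta=(\theta^0,\theta^1)$ be periodic with mean zero in $t$, and that $\mu_j=\Omega(X_j,F)$ be independent of $t$ for $j=0,1$. With $g_{jk}=\langle X_j,X_k\rangle$, formula \eqref{rule} turns this requirement into the linear system
\begin{equation}\label{second}
\sum_{k=0}^1\Big(g_{jk}\dot\theta^k-\Omega(X_j,X_k)\theta^k\Big)+\mu_j=\Omega(X_j,N),\qquad j=0,1,
\end{equation}
for $\theta(t,a_1)$ and $\mu(a_1)$.

Let $g^\circ(t)$ be the Gram matrix of $\dot c$ and $Y_1$, which is positive-definite for real $t$. For bounded holomorphic $f$ on $\mathcal O_r$, the equation $g^\circ\dot\theta+\mu=f$ has a unique solution, given by
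\[
\mu=\Big(\oint(g^\circ)^{-1}\Big)^{-1}\oint(g^\circ)^{-1}f
\]
and integration. The suprema of $\theta$, $\dot\theta$, $\mu$ are at most $C\sup|f|$, uniformly for small $r$. Because $\Omega(\dot c,Y_1)=0$, the operator in \eqref{second} differs from this one by $O(r_0+\delta)$. A Neumann series therefore solves \eqref{second} uniquely when $r_0$ and $\delta$ are small.

The coefficients and right side of \eqref{second} involve only $X_0$, $X_1$, $X_{00}$, $X_{01}$, and so does $\dot N$. Hence $F$ and $\dot F$ are again bounded, holomorphic and Lipschitz functions of $X\in\mathcal B_r$ in the supremum norm on $\mathcal O_r$. The norm of $\mathcal B_{r'}$ requires at most one further derivative of $F$ or $\dot F$, which Cauchy's estimate supplies. Theorem \ref{ck} gives $X(t,a_1,a_2)$ with $X_2=F(X)$ and $X=X^\circ$ at $a_2=0$.

By construction $\det(X_0,X_1,X_2)=\det(X_0,X_1,N)=1$, and $\sigma_{02}=\mu_0$ and $\sigma_{12}=\mu_1$ are independent of $t$. Since $\sigma$ is closed,
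\[
\partial_{a_2}\sigma_{01}=\partial_{a_1}\sigma_{02}-\partial_t\sigma_{12}=\partial_{a_1}\sigma_{02}.
\]
So $\sigma_{01}$, which is independent of $t$ at $a_2=0$, remains so. This proves \eqref{system}. At $a=0$ we have $N=Y_2$, and the right side of \eqref{second} vanishes by Lemma \ref{jet}. Thus $\mu_0=\mu_1=0$ there, and $\sigma=0$ along the curve.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Let $\Gamma\subset\R^3$ be a real-analytic embedded closed curve.
\begin{enumerate}
\item Every neighborhood of $\Gamma$ contains a real-analytic solid torus $M$, with core $\Gamma$, that carries a linearly stable real-analytic steady flow. The curve $\Gamma$ is a streamline, and the Bernoulli function is not constant.
\item For each $k\ge2$, every smooth container sufficiently close to $M$ in $C^{k+5}$ carries a linearly stable steady flow of class $C^k$ with nonconstant Bernoulli function.
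\end{enumerate}
\end{theorem}

\begin{proof}
Take $X$ from Proposition \ref{extend}. It is a local diffeomorphism and is injective on $\{a=0\}$. Hence for small $\varepsilon$ it embeds $(\R/T\mathbb Z)\times\{|a|\le\varepsilon\}$ as a solid torus $M_\varepsilon$. The field $u=X_*\partial_t$ is tangent to $\partial M_\varepsilon$ and divergence-free, and its flow satisfies $\eta(T)=\id$. By \eqref{system} and Lemma \ref{steady}, it is a cyclic steady flow with $\tau=T$ and $R=\id$.

As $\varepsilon$ decreases we are restricting one fixed flow to smaller invariant sets. So $\tau$ is unchanged, and the lower bound $\lambda$ for $\Lambda$ does not decrease. On the other hand $\omega=0$ on $\Gamma$, so $\max_{M_\varepsilon}|\omega|=O(\varepsilon)$. For small $\varepsilon$ the flow is therefore subcritical, and it is linearly stable by Corollary \ref{subcritical}. Finally, $\langle\omega\times u,X_1\rangle=\sigma_{01}$ is nonzero when $a_2=0$ and $a_1\neq0$ is small, so the Bernoulli function is not constant. This proves (1).

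Part (2) follows from Theorem \ref{persist} with $R=\id$ and Corollary \ref{subcritical}. The condition $u\times\omega\not\equiv0$ is preserved by $C^1$-small changes.
\end{proof}

\begin{rem}
Containers with no nontrivial Euclidean symmetry are dense, so Theorem \ref{main} gives stable flows with no such symmetry, in solid tori of every tame knot type. All their streamlines are closed and have a common period. This is special among vector fields, and Corollary \ref{bounded} shows that some restriction of this kind is unavoidable. By Theorem \ref{persist}, however, it is not special among containers: the vorticity adjusts to a change of shape so that the particles still return together.
\end{rem}

\end{document}
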